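\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{teorema}{Theorem}
\renewcommand{\theteorema}{\Alph{teorema}}
\newtheorem{corol}[teorema]{Corollary}
\numberwithin{equation}{section}

\title[Nearly round rotation sets]{Nearly round rotation sets for smooth conservative torus diffeomorphisms}
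\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\varepsilon>0$ we construct an area-preserving $C^\infty$ diffeomorphism of the two-torus, isotopic to the identity, whose rotation set lies in the closed unit disk and contains the unit circle outside a set of length less than $\varepsilon$. Thus the rotation set of a smooth diffeomorphism can have uncountably many extreme points, and they can fill most of its boundary. The proof realizes the subdivision of a conic by an exact renormalization of torus maps. An identity between commutators of shears then turns the successive renormalization steps into perturbations that are summable in the $C^\infty$ topology.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The shape of smooth rotation sets}

The rotation set of a torus homeomorphism isotopic to the identity is the set of asymptotic velocities of its lifted orbits. Misiurewicz and Ziemian \cite{MZ89} proved that it is compact and convex. Deciding which convex sets occur, and in which regularity, has since been a central problem of rotation theory.

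Kwapisz realized every rational polygon \cite{Kw92}. He then constructed a $C^1$ diffeomorphism whose rotation set has infinitely many extreme points, and asked for a $C^\infty$ example \cite{Kw95}. Boyland, de Carvalho and Hall \cite{BCH} found homeomorphisms with totally irrational extreme rotation vectors. In all these examples the extreme points form a countable set with at most two accumulation points. On the side of restrictions, Le Calvez and Tal \cite{LT} showed that a boundary segment of irrational slope cannot have a rational point in its interior. Whether there can be uncountably many extreme points is recorded as open in \cite{GT24}, and whether a diffeomorphism can have a round rotation set is the motivation of \cite{PBC}.

The essential factors of Garc\'ia-Sassi and Tal \cite{GT24,GT26} show that preserving area imposes no restriction: every rotation set with nonempty interior is realized by a mixing conservative homeomorphism. These models are only continuous, which leaves the role of smoothness undecided. We show that the extreme points of a rotation set can form a set of positive length, even when the map is both $C^\infty$ and conservative.

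\subsection{Main results}

Write $\rho(F)$ for the rotation set of a lift $F$, and $\mathbb D$ for the closed unit disk.

\begin{teorema}[\textbf{Nearly round rotation sets}]\label{thmA}
For every $\varepsilon>0$ there is an area-preserving $C^\infty$ diffeomorphism $f$ of $\T^2$, isotopic to the identity, with a lift $F$ such that:
\begin{enumerate}
\item $\rho(F)\subset\mathbb D$;
\item $\rho(F)\cap\partial\mathbb D$ has length greater than $2\pi-\varepsilon$.
\end{enumerate}
\end{teorema}

Every point of $\rho(F)\cap\partial\mathbb D$ is extreme, and only countably many of them lie on rational lines. This gives the following.

\begin{corol}[Extreme points of smooth rotation sets]
There is an area-preserving $C^\infty$ diffeomorphism of $\T^2$ whose rotation set has uncountably many totally irrational extreme points. They can be made to occupy a proportion of the length of the boundary arbitrarily close to one.
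\end{corol}

The essential factor of $f$ has the same rotation set, and it is topologically mixing and infinitely continuum-wise expansive \cite{GT26}. Since $f$ is $C^\infty$, the factor has a unique measure of maxim, which is Bernoulli and has full support \cite{CGLT}. After a conjugacy this measure is area \cite{GT26}.

\begin{corol}[Bernoulli models]
The rotation sets of Theorem~\ref{thmA} are also realized by topologically mixing, infinitely continuum-wise expansive homeomorphisms for which area is Bernoulli and is the unique measure of maximal entropy.
\end{corol}

We do not obtain the whole disk. The construction gives up small arcs next to the rational points of the circle. Near such a point there is a periodic orbit of fixed period, whereas our smoothing needs return times that tend to infinity. Whether a round disk is the rotation set of a $C^\infty$ diffeomorphism is not decided here.

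\subsection{Outline of the proof}

An orbit segment has a class in $\R^3$, made of its displacement and its duration. An arc of a conic is described by three classes $a,b,c$: its endpoints $a,c$ and the intersection $b$ of the tangents at them. Its two halves are described by
\begin{equation}\label{eq:split}
(a,u,m)\quad\text{and}\quad(m,v,c),\qquad\text{where } u=a+b,\quad v=b+c,\quad m=u+v.
\end{equation}
We represent the arc by a \emph{block}. This is a rectangle in the torus with three families of returning orbits, of classes $a,b,c$, such that every other return is much less efficient. One modification inside the rectangle replaces the block by two smaller blocks with the classes \eqref{eq:split}. The modification is a product of boundedly many commutators of shears.

These modifications all have the same size at their own scale, so their $C^r$ norms blow up. The main analytic step expresses a commutator supported at scale $\lambda$ as a word of bounded length in commutators at scale one. The word contains a steep part, which can be installed in advance. The part that depends on the desired commutator has size $\lambda^2$ in every $C^r$ norm. Each generation of blocks therefore makes the next one cheap. The length of the word is compensated by spreading it along an orbit segment.

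Section~\ref{sec:prelim} introduces the basic tools. Section~\ref{sec:braids} realizes braid diagrams by shears, and Section~\ref{sec:blocks} constructs and splits blocks. Section~\ref{sec:amp} proves the commutator identity. Section~\ref{sec:proof} proves Theorem~\ref{thmA}.

\subsection{Related constructions}

The rule \eqref{eq:split} is de Casteljau's subdivision of a quadratic curve. Removing unwanted orbits by successive modifications in disks is in the spirit of de Carvalho's pruning \cite{dC}, and the examples of \cite{Kw95,BCH} also come from restricting the itineraries of a horseshoe. The transitions between crossing strands that we must control are of the kind forced by \cite{LT}.

The principle that small perturbations near a flat tangency produce prescribed compositions of shears at a small scale goes back to Turaev \cite{Tu} and to Gonchenko, Turaev and Shilnikov \cite{GTS}. Here we need an exact form of it that can be nested infinitely often with prescribed return times. Localizing a map by a commutator is a classical device for diffeomorphism groups; see \cite{BIP}. The final change of cross-section uses an argument of Schwartzman \cite{Sc}, as was done for rotation sets by Kwapisz \cite{Kw02}.

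\section{Preliminaries and notation}\label{sec:prelim}

Points of the plane are written $(x,z)$, and $z$ is called the \emph{height}. We write $\|\cdot\|_r$ for the $C^r$ norm and $C_r$ for constants that may depend on $r$. A map supported in a disk of $\T^2$ is always lifted to a map supported in the lifts of that disk.

\subsection{Rotation sets and rotation cones}

The rotation set $\rho(F)$ consists of the limits of $(F^{n_i}p_i-p_i)/n_i$ with $p_i\in\R^2$ and $n_i\to\infty$. It is unchanged by conjugacies isotopic to the identity. The \emph{rotation cone} is
\[
\Cone(F)=\{(ty,t):y\in\rho(F),\ t\ge0\}\subset\R^3.
\]

\begin{theorem}[\cite{MZ89,MZ91}]\label{thm:MZ}
The set $\rho(F)$ is compact and convex. If $F_k\to F$ uniformly, then every limit of points $y_k\in\rho(F_k)$ belongs to $\rho(F)$. If moreover $\rho(F)$ has nonempty interior, then $\rho(F_k)\to\rho(F)$ in the Hausdorff metric.
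\end{theorem}

\begin{lemma}\label{lem:section}
Let $F$ lift an area-preserving $C^\infty$ diffeomorphism isotopic to the identity. Suppose that $A\in\mathrm{GL}_3(\Q)$ maps $\Cone(F)\setminus\{0\}$ into the half-space where the last coordinate $t$ is positive. Then $A\Cone(F)$ is the rotation cone of a lift of another such diffeomorphism.
\end{lemma}

\begin{proof}
A smooth area-preserving isotopy from the identity to $F$ defines a volume-preserving flow on $\R^3$ that commutes with $\Z^3$. Its asymptotic velocities span $\Cone(F)$. Rescale $A$ so that $A^{-1}$ is integral, and conjugate the flow by $A$. The new flow $\phi_s$ still commutes with $\Z^3$, and its asymptotic velocities span $A\Cone(F)$.

For large $L$ we have $t\circ\phi_L>t$ everywhere. Hence $\vartheta=\frac1L\int_0^Lt\circ\phi_s\,ds$ has positive derivative along the flow, and $\vartheta-t$ is periodic. It defines a fibration $\T^3\to\R/\Z$ in a primitive class, whose fibre is a torus with fundamental group $\Z^2\times\{0\}$. The return map to this fibre acts trivially on that group and preserves a smooth area form. By Moser's theorem we may take this form to be standard. Lift the return map by flowing from $\{\vartheta=0\}$ to $\{\vartheta=1\}$ and translating by $(0,0,-1)$. Its rotation cone is $A\Cone(F)$.
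\end{proof}

\subsection{Shears and bricks}

For smooth functions $\sigma,\tau$, called the horizontal and vertical \emph{profiles}, put
\[
H_\sigma(x,z)=(x+\sigma(z),z),\qquad V_\tau(x,z)=(x,z+\tau(x)).
\]

\begin{definition}[Brick]
A \emph{brick} is a map $[H_\sigma,V_\tau]^{\pm1}$ with compactly supported profiles, where $[H,V]=HVH^{-1}V^{-1}$. It \emph{fits} in a rectangle $J\times J'$ if $\supp\tau$ lies in a nonempty interval whose closed $\|\sigma\|_0$-neighbourhood is contained in $J$, and $\supp\sigma$ lies in a nonempty interval whose closed $\|\tau\|_0$-neighbourhood is contained in $J'$.
\end{definition}

\begin{lemma}\label{lem:bricks}
\leavevmode
\begin{enumerate}
\item A brick is supported in any rectangle in which it fits.
\item Suppose that $[H_{\sigma_i},V_{\tau_j}]$ fits in $J_j\times J'_i$ for all $i,j$, where the $J_j$ are pairwise disjoint and so are the $J'_i$. Then $[H_{\sum\sigma_i},V_{\sum\tau_j}]$ is the product of these bricks.
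\item A shear whose profile is bounded by $L$ on $[-2L,2L]$ agrees on $[-L,L]^2$ with a brick fitting in $[-6L,6L]^2$. One profile of the brick depends only on $L$, and the other is the given profile times a fixed cut-off function.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\notin J$, both vertical shears act trivially in the computation of $[H_\sigma,V_\tau](x,z)$. If $z\notin J'$, both horizontal shears do. This proves (1). In the same way, for a point of $J_j\times J'_i$ only the summands $\sigma_i$ and $\tau_j$ act, and all other points are fixed. This proves (2).

For (3), cut off $\sigma$ so that it is supported in $[-2L,2L]$. Choose $0\le\chi\le4L$ with the same support condition and $\chi=4L$ on $[-L,L]$. Then $V_\chi H_\sigma^{-1}V_\chi^{-1}$ fixes $[-L,L]^2$ pointwise, so $[H_\sigma,V_\chi]=H_\sigma$ there. The vertical case is symmetric.
\end{proof}

\section{Realization of braid diagrams}\label{sec:braids}

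For the three letters $w\in\{a,b,c\}$ set $x_a=-4$, $x_b=0$, $x_c=4$. Define the incoming and outgoing \emph{lanes}
\[
I_w=\{|x-x_w|\le1,\ z\ge-1\},\qquad O_w=\{|x+x_w|\le1,\ z\le1\},
\]
and let $I$ and $O$ be their respective unions. The incoming lanes occur from left to right in the order $a,b,c$, and the outgoing lanes in the order $c,b,a$. Put $D=[-7,7]\times[-R,R]$, where $R$ is a large constant to be fixed.

\begin{definition}[Diagram]
A \emph{diagram} consists of finitely many points of $[-\frac92,\frac92]$, called \emph{strands}, and a finite sequence of \emph{moves}. In a move, one strand slides by at most $\frac12$ and \emph{passes over} the strands between its old and new positions. A \emph{path} follows a strand, except that it may \emph{jump} from a strand being passed over onto the moving strand.

The diagram is \emph{$\delta$-separated} if distinct strands are at distance at least $4\delta$ before and after each move. The \emph{column} of a strand at position $x_0$ is the strip $|x-x_0|<\delta$. Its \emph{square} is the closed square of side $\delta$ centred at $(x_0,0)$.
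\end{definition}

\begin{proposition}\label{prop:braid}
Given $n$, there are $R_0,\delta_0>0$ with the following property. Let $R\ge R_0$ and $\delta\le\delta_0$. For every $\delta$-separated diagram with at most $n$ moves there is a product $\psi$ of at most $6n+3$ bricks fitting in $D$, with profiles of $C^r$ norm at most $C_r\delta^{-r}$, such that:
\begin{enumerate}
\item $\psi$ translates the initial square of each strand onto its final square;
\item if $p\in I$ and $\psi(p)\in O$, there is a path from a strand $s$ to a strand $s'$ such that $p$ lies in the initial column of $s$ at height at most $\delta$, and $\psi(p)$ lies in the final column of $s'$ at height at least $-\delta$. If this path has no jump, then $\psi(p)$ is at least as high as $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first construct a product of shears, and then replace them by bricks. Put $K=n+4$ and assume $\delta\le1/(4n+10)$.

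\smallskip\noindent\emph{Gates.} For a given position of the strands, a \emph{gate} is a map $V_\tau H_\sigma V_\tau$ with the following profiles. The function $0\le\tau\le K$ vanishes over the squares and equals $K$ off the columns. The function $0\le\sigma\le2\delta$ vanishes for $|z|\le\delta/2$ and for $|z|\ge K+1$, and equals $2\delta$ for $\delta\le|z|\le K$. A gate fixes the squares pointwise and never lowers a point.

Say that a point \emph{clears} the gate if it lies in a column at both vertical shears and has $|z|\le K$ between them. A shift by at most $2\delta$ cannot carry a point to another column, and a shift by $2\delta$ carries it out of its own. Hence a point that clears the gate stays in one column and has $|z|<\delta$ between the vertical shears. It enters below height $\delta$ and leaves above height $-\delta$.

\smallskip\noindent\emph{Moves.} A move of the strand $s$ by $d$ is realized by $V_{\tau'}^{-1}H_\sigma V_\tau$. Here $0\le\tau,\tau'\le1$ equal $1$ on the old and the new column of $s$, respectively, and vanish on the columns of the other strands. The profile $\sigma$ takes values between $0$ and $d$, is supported in $[\frac12,\frac32]$, and equals $d$ on $[\frac34,\frac54]$. This map translates the square of $s$ and fixes the other squares.

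Consider a point that starts in a column above height $-\delta$ and ends in a column below height $\delta$. There are three cases.
\begin{itemize}
\item It starts with $s$. Then it is raised by $1$, so it must be lowered again. Thus it ends with $s$, at its original height.
\item It neither starts nor ends with $s$. Then its height is constant and less than $\delta$, so it is fixed.
\item It starts with another strand and ends with $s$. Its shift lies between $0$ and $d$, so by separation that strand is passed over by $s$.
\end{itemize}

Let $\Psi$ be the composition of the moves, with a gate before and after each of them. It satisfies (1). Let $p\in I$. Each move lowers a point by at most $1$, so the height always exceeds $-K$. If the point fails to clear a gate, its height is at least $3$ from then on, and $\Psi(p)\notin O$. If it clears all gates, the three cases above give the path in (2).

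The point also stays in $|x|\le6$ throughout. Indeed, until it fails a gate it reaches each gate with $|x|\le\frac{11}2$. Afterwards it is too high to be shifted by a move, and each gate shifts it by at most $2\delta$.

\smallskip\noindent\emph{Cut-off.} Replace each horizontal shear $H_\sigma$ by $[H_\sigma,V_\chi]$, where $-3K\le\chi\le0$ equals $-3K$ on $[-6,6]$ and is supported in $[-\frac{13}2,\frac{13}2]$. The two maps agree on $[-6,6]\times[-K,\infty)$.

For a vertical shear $V_\tau$, choose $\tilde\tau$ supported in $[-\frac{13}2,\frac{13}2]$ with
\[
\tilde\tau(x-\tfrac14)-\tilde\tau(x)=\tau(x)\qquad\text{for }|x|\le6.
\]
It is obtained by cutting off $-\tau$, summing boundedly many translates, and cutting off again. Thus $\|\tilde\tau\|_0\le C$, with $C$ depending only on $n$. Replace $V_\tau$ by $[H_\chi,V_{\tilde\tau}]$, where now $0\le\chi\le\frac14$ equals $\frac14$ for $|z|\le R-C-1$ and vanishes for $|z|\ge R-C$. The two maps agree when $|x|\le6$ and $|z|\le R-3C-1$.

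For large $R$ all these bricks fit in $D$, and each changes heights by an amount bounded independently of $R$ and $\delta$. So their product $\psi$ agrees with $\Psi$ on the squares and on the points of $I$ of height at most $R/2$. It sends the other points of $I$ above height $1$, hence outside $O$. This proves (1) and (2). All profiles vary at scale at least $\delta$, which gives the norm bound.
\end{proof}

A \emph{version} of a map $\psi$ supported in $D$ is a map $\psi\circ\nu$, where $\nu$ is supported in the complement of $D\cup O$. Since $I\cap O\subset D$, properties (1) and (2) also hold for every version of $\psi$.

\section{Blocks and their subdivision}\label{sec:blocks}

\subsection{The splitting and closing diagrams}

The \emph{closing diagram} has one strand, which travels from $x_a$ to $-x_a$.

The \emph{splitting diagram} has seven \emph{left} strands $a_1,u_1,u_2,m_1,\dots,m_4$ and seven \emph{right} strands $c_1,v_1,v_2,n_1,\dots,n_4$. Their initial and final orders are
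\begin{equation}\label{eq:orders}
\begin{gathered}
\underbrace{n_3\,[m_1\,u_1\,a_1]}_{I_a}\qquad
\underbrace{n_4\,m_2\,v_2\,u_2\,n_2\,m_4}_{I_b}\qquad
\underbrace{[c_1\,v_1\,n_1]\,m_3}_{I_c},\\[1ex]
\underbrace{[n_4\,v_2\,c_1]\,m_2}_{O_c}\qquad
\underbrace{n_3\,m_1\,v_1\,u_1\,n_1\,m_3}_{O_b}\qquad
\underbrace{n_2\,[a_1\,u_2\,m_4]}_{O_a}.
\end{gathered}
\end{equation}
The bracketed triples are called \emph{bundles}. They lie at offsets $-4\delta,0,4\delta$ from the middle of their lane. The remaining strands of lanes $a$ and $c$ lie at offsets $-\frac14$ and $\frac14$, respectively. The strands of lane $b$ lie at six fixed offsets in $[-\frac14,\frac14]$, the same in both rows. Thus a final strand outside the bundles has the same letter and offset as the initial strand with the next index. We call the latter its \emph{continuation}.

The crossings occur in three stages.
\begin{enumerate}
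\item The strands $n_4,m_2,v_2$ pass over the four strands on their left. The strands $m_4,n_2,u_2$ pass over the four strands on their right.
\item The strand $c_1$ passes over $a_1,u_1,m_1,n_3$. Then $a_1$ passes over $v_1,n_1,m_3$. The order is now
\[
n_4\,m_2\,v_2\,c_1\ \mid\ n_3\,m_1\,u_1\,v_1\,n_1\,m_3\ \mid\ a_1\,u_2\,n_2\,m_4.
\]
\item The strands $v_2$ and $c_1$ pass over $m_2$, the strand $v_1$ passes over $u_1$, and $n_2$ passes over $u_2$ and $a_1$.
\end{enumerate}
We add moves without crossings to open the bundles at the start, to make room, and to reach the final positions. Their number is independent of $\delta$, and the diagram is $\delta$-separated for all small $\delta$.

A path from $I_w$ to $O_{w'}$ has \emph{type} $ww'$.

\begin{lemma}\label{lem:diagram}
The splitting diagram has the following properties.
\begin{enumerate}
\item No path has type $bb$.
\item A path with a jump either has type $ac$ or $ca$, or goes from a left strand to a right strand.
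\item Consider two paths, the second starting on the continuation of the final strand of the first. If their types are $ab,ba$, the first follows $u_1$ without jumping. If their types are $cb,bc$, the second follows $v_2$ without jumping.
\end{enumerate}
\end{lemma}

\begin{proof}
Jumps in stage (3) go from a left strand to a right strand with the same outgoing lane. Strands from $I_b$ are passed over only in that stage, and none of them ends in $O_b$. This proves (1).

A first jump in stage (1) or (2) goes from a strand starting in $I_a$ to one ending in $O_c$, or from a strand starting in $I_c$ to one ending in $O_a$. The new strand is not passed over again before stage (3). This proves (2).

A path of type $ba$ starts on $u_2$, $n_2$ or $m_4$. So the preceding path ends on $u_1$, $n_1$ or $m_3$. These never pass over another strand, and only $u_1$ starts in $I_a$. A path of type $bc$ starts on $n_4$, $m_2$ or $v_2$. So the preceding path ends on $n_3$, $m_1$ or $v_1$. The first two start in $I_a$ and never pass over another strand. Hence, for types $cb,bc$, the second path starts on $v_2$, which is never passed over.
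\end{proof}

Fix $R\ge10$ and $\theta\le1/(32R)$ so that Proposition~\ref{prop:braid} applies to both diagrams for all $\delta\le\theta$. It gives the \emph{splitting map of ratio $\delta$} and, taking $\delta=\theta$, the \emph{closing map}.

\subsection{Networks}

Let $g$ be a torus homeomorphism with a lift $G$. A \emph{node} is an embedded rectangle in the torus, identified by an affine chart with a rectangle containing $D$. Lanes and heights in a node refer to its chart. The outgoing and incoming \emph{cores} of the letter $w$ are the closed unit squares centred at $(-x_w,0)$ and $(x_w,0)$.

Suppose finitely many disjoint nodes are given. A \emph{chain} is a sequence $p_0,\dots,p_n$ in the plane such that each $p_{i+1}$ either equals $G(p_i)$ or lies in the same lifted node as $G(p_i)$. Its \emph{class} is $(p_n-p_0,n)$.

A \emph{return} to a node $N$ is a chain with $n\ge1$ such that $p_0\in\widetilde N$ and $p_n=G(p_{n-1})\in\widetilde N+j$ for a lift $\widetilde N$ and some $j\in\Z^2$, and no other point lies over $N$. For returns we use the integer class $(j,n)$. The class of a concatenation of returns differs from the sum of their integer classes by a bounded amount.

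Given a basis $(a,b,c)$ of $\Z^3$, write $y\succeq y'$ if $y-y'$ is a nonnegative combination of $a,-b,c$. Put
\[
e=a-b+c.
\]
Then $w+e\succeq0$ for each letter $w$. Any bounded set of vectors is $\succeq-Ce$ for some $C$.

\begin{definition}[Block]\label{def:block}
A node $N$ with a basis $(a,b,c)$ is a \emph{block} if the following hold.
\begin{enumerate}
\item[(B1)] For each letter $w$, an iterate of $g$ translates the outgoing core of $w$ onto its incoming core, with class $w$. The intermediate images meet no node.
\item[(B2)] Every return, from $p\in N$ to $p'\in N$, is of one of two kinds. A \emph{step} has class $w\in\{a,b,c\}$, with $p\in O_w$, $p'\in I_w$, and $p'$ at least as high as $p$. An \emph{exit} has class
\[
\succeq e+\bigl(\one_{O_b}(p)+\one_{I_b}(p')\bigr)b.
\]
\item[(B3)] There is $C$ such that every chain avoiding $N$, except possibly at its ends, has class $\succeq-Ce$.
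\end{enumerate}
A \emph{network} is a map $g$ with a lift and finitely many disjoint nodes, all of which are blocks.
\end{definition}

\begin{lemma}\label{lem:initial}
There is an area-preserving $C^\infty$ network $g_0$ with the single node $D$ and basis
\[
a=(1,0,1),\qquad b=(1,-1,2),\qquad c=(0,0,1).
\]
Moreover, $\alpha+\beta$ and $\beta+\gamma$ are bounded below over all classes $\alpha a+\beta b+\gamma c$ of chains.
\end{lemma}

\begin{proof}
Identify $\T^2$ linearly with $\R^2/(16\Z\times\ell\Z)$, where $\ell=4R$. Note that $e=(0,1,0)$ is the upward period. Let $\Gamma=V_\tau H_\sigma V_\tau$ be a periodic gate with $\delta=1$ and strands at $4\Z$. Thus $0\le\tau\le K$ vanishes within $\frac12$ of $4\Z$ and equals a large constant $K$ off the columns. The profile $0\le\sigma\le2$ vanishes within $\frac12$ of $\ell\Z$ and equals $2$ at distance at least $1$ from $\ell\Z$. Let $0\le\tau'\le\ell$ be $16$-periodic, equal to $\ell$ on the column at $8$ and to $0$ on the columns at $-4,0,4$. Define
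\[
G_0=V_{\tau'}^{-1}\circ\Gamma+(8,0).
\]
Property (B1) is immediate.

Call an iterate \emph{regular} if the point lies in a column at both vertical shears of $\Gamma$. As before, it then stays in one column under $\Gamma$, and its height between the two shears is within $1$ of $\ell\Z$. Along consecutive regular iterates, add back the drops caused by $\tau'$. The corrected height is nondecreasing, and so is the nearby multiple of $\ell$, which we call the \emph{level}.

Consider a return from $p$ to $p'$ made of regular iterates. It travels $k\ge1$ times between columns at $-4,0,4$ modulo $16$. Its class is $w_1+\dots+w_k+je$, where the letters $w_i$ either all equal $b$ or alternate between $a$ and $c$. Each of the $k-1$ intermediate stops lies outside $D$, so the level increases there. One more period is climbed at the start if $p\notin O$, and one at the end if $p'\notin I$. Hence
\[
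j\ge k-1+i,\qquad\text{where } i=2-\one_O(p)-\one_I(p').
\]
If $j=0$, the return is a step. If $j\ge1$ and the letters are $a,c$, its class is $\succeq e$. If $j\ge1$ and the letters are $b$, its class is
\[
e+(2-i)b+\bigl[(j-1)e+(k-2+i)b\bigr].
\]
The bracket is $\succeq0$ because $j-1\ge\max(0,k-2+i)$. So (B2) holds for these returns.

The same count shows that a run of regular iterates avoiding $D$ has class $\succeq-Ce$, with $C$ independent of $K$. Every other iterate has class $\succeq(K/\ell-C)e$. For large $K$ this proves (B3), and it shows that all remaining returns have class $\succeq e$.

Finally, for a class $(X,Z,n)$ we have $\alpha+\beta=X$ and $\beta+\gamma=n-X$. Each iterate increases $x$ by an amount between $8$ and $10$. So $0\le X\le n$ for orbit segments. For a return, $8n-14\le16X\le10n+14$ and $X$ is an integer, so again $0\le X\le n$. A chain is a concatenation of returns and at most two orbit segments, up to a bounded error.
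\end{proof}

\subsection{Splitting a block}

\begin{proposition}\label{prop:split}
Let $N$ be a block of a network $g$, with basis $(a,b,c)$. Let $\psi$ be supported in $N$ and be a version of the splitting map of ratio $\delta\le\theta$. Let $N'$ and $N''$ be copies of $[-4R,4R]^2$, scaled by $\delta$ and centred in the outgoing cores of $a$ and $c$.

Then $\psi\circ g$ is a network in which $N$ is replaced by $N'$ and $N''$, with the bases $(a,u,m)$ and $(m,v,c)$ of \eqref{eq:split}. Before an outgoing core of $N'$ or $N''$ completes its return, its images in $N$ are translates of it, centred at height $0$ in outgoing cores of $N$. For a core of class $\alpha a+\beta b+\gamma c$ there are $\alpha+\beta+\gamma$ such images, counting the core itself.
\end{proposition}

\begin{proof}
Chains of the new system are chains of the old one, and the core orbits of the other blocks avoid $N$. So the other blocks remain blocks.

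The squares $N',N''$ lie in the outgoing cores of $a,c$ and meet no final column outside their bundle. By \eqref{eq:orders}, the strands
\[
(a_1),\ (u_1,u_2),\ (m_1,\dots,m_4)\qquad\text{and}\qquad(n_1,\dots,n_4),\ (v_1,v_2),\ (c_1)
\]
join the outgoing cores of $N'$ and $N''$ to the corresponding incoming cores. Their classes are $a,u,m$ and $m,v,c$. Proposition~\ref{prop:braid}(1) gives (B1) and the last two assertions. It remains to prove (B2) and (B3).

\smallskip\noindent\emph{The word of a chain.} Cut a new chain into old returns to $N$. At a \emph{visit} to $N$ the chain arrives at a point $q$, is moved to $\psi(q)$, and may then be displaced within $N'$ or $N''$. Record each step by its letter. Record each exit by $e$, preceded by $b$ if it starts in $O_b$ and followed by $b$ if it ends in $I_b$. The total class of the returns is $\succeq$ the sum of the resulting word.

Two adjacent letters $w,w'\in\{a,b,c\}$ are separated by a visit with $q\in I_w$ and $\psi(q)\in O_{w'}$. Call it a \emph{live} visit. Proposition~\ref{prop:braid}(2) assigns to it a path of type $ww'$. In particular the word contains no $bb$. We claim:
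\begin{itemize}
\item[$(*)$] A step between two live visits does one of the following. It starts in $N'$ and joins the two left bundles; or it starts in $N''$ and joins the two right bundles; or it joins a strand outside the bundles to its continuation.
\end{itemize}
Steps starting in $N'$ or $N''$ are translations by (B1), which gives the first two cases. Any other such step starts in a final column at height at least $-\delta$. It ends at height at most $\delta$ and does not go down. So it starts at height $|z|\le\delta$, inside a core, and is again a translation. Its column is not in a bundle, since it does not start in $N'\cup N''$. This proves $(*)$.

By $(*)$ and Lemma~\ref{lem:diagram}(2), along a subword containing none of $e,ac,ca$, the chain never goes from a right strand to a left strand. If such a subword starts and ends on strands of the same family, it contains no jump.

\smallskip\noindent\emph{The left block.} Let $\succeq'$ be the order generated by $a,-u,m$, and put $e'=a-u+m=m-b$. The vectors
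\[
-b=a-u,\qquad v=m-u,\qquad c=v-b
\]
are $\succeq'0$. Hence $\succeq$ implies $\succeq'$.

Consider a return to $N'$ from $p$ to $p'$. Its word starts with $a$. Append a final $a$, which is consistent with the discussion above because $p'\in O_a$. We obtain $aY_1aY_2a\cdots Y_ka$, where no $Y_i$ contains $a$. The class of the return is $\succeq'$ the sum of the \emph{pieces} $Y_ia$.

A piece with $Y$ empty has sum $a$. A piece with $Y=b$ has sum $u$; call it \emph{negative}. Otherwise $Y$ has $j\ge1$ letters from $\{c,e\}$, of which $j'$ equal $e$, and it has $j+1-j''$ letters $b$, with $j''\ge0$. Since $e\succeq'c-b$, the sum of the piece is
\[
\succeq' m+(j-1)v+(j'+j'')(-b).
\]
This is always $\succeq'0$. It is $\succeq'e'$ if $j'+j''\ge1$, in which case we call the piece \emph{expensive}. A piece is expensive whenever $aYa$ contains $e$, $ac$ or $ca$.

Suppose that no piece is expensive. The return starts and ends on left strands, so it has no jump. By $(*)$ it ends as soon as it reaches the left bundle. Thus it follows one of the three left loops. Proposition~\ref{prop:braid}(2) shows that it is a step for $N'$.

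Suppose now that there are $i\ge1$ expensive pieces. By Lemma~\ref{lem:diagram}(3), a negative piece starts on $u_1$. If it is the first piece, then $p$ lies in the outgoing lane $O'_u$ of $N'$. Otherwise the preceding step $a$ does not start in $N'$. By $(*)$ that step is not preceded by a live visit, so it is preceded by $e$. Thus:
\begin{itemize}
\item[$(**)$] Every negative piece other than the first piece immediately follows an expensive piece.
\end{itemize}
If a negative piece comes after the last expensive piece, there is no jump from that piece on. The return then ends along $u_2$, and $p'$ lies in the incoming lane $I'_u$ of $N'$. Consequently the number of negative pieces is at most
\[
i-1+\one_{O'_u}(p)+\one_{I'_u}(p').
\]
Since $e'+u\succeq'0$ and $-u\succeq'0$, the return has class $\succeq'e'+(\one_{O'_u}(p)+\one_{I'_u}(p'))u$. This proves (B2).

Consider a chain avoiding $N'$. Its parts before the first and after the last visit to $N$ are controlled by (B3) for $N$. The parts of its word before the first and after the last $a$ have sum $\succeq'b$, as does the whole word if it contains no $a$. The pieces in between satisfy $(**)$, so their sum is $\succeq'u$. This proves (B3).

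\smallskip\noindent\emph{The right block.} Reverse time and the sign of the height, and exchange $a\leftrightarrow c$, $u\leftrightarrow v$, incoming with outgoing, and left with right. This preserves Definition~\ref{def:block}, Proposition~\ref{prop:braid}(2), Lemma~\ref{lem:diagram} and $(*)$, which are all that we used. So the same proof applies to $N''$. Explicitly, one cuts the word at the letters $c$. A negative piece ends along $v_2$, and it is either the last piece or is followed by an expensive one.
\end{proof}

\subsection{The conic and the closing of blocks}

From now on $a,b,c$ denote the basis of Lemma~\ref{lem:initial}. For $\xi,\eta\in\R^2$ put
\[
\xi\eta=\xi_1\eta_1\,a+(\xi_1\eta_2+\xi_2\eta_1)\,b+\xi_2\eta_2\,c.
\]
The vectors $\xi^2$ form the boundary of the convex cone
\[
\K=\{\alpha a+\beta b+\gamma c:\ \alpha,\gamma\ge0,\ \beta^2\le4\alpha\gamma\}.
\]
Every block obtained from $g_0$ by splittings has basis $(\xi^2,\xi\eta,\eta^2)$ for a pair $(\xi,\eta)$, called its \emph{endpoints}. The initial pair is $((1,0),(0,1))$, and splitting replaces $(\xi,\eta)$ by $(\xi,\xi+\eta)$ and $(\xi+\eta,\eta)$. Put $|\xi|=\xi_1+\xi_2$. The \emph{interval} of the block is the Farey interval $[\xi_2/|\xi|,\eta_2/|\eta|]$, of length $1/(|\xi||\eta|)$. The intervals of the blocks of the network tile $[0,1]$.

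\begin{proposition}\label{prop:close}
Let $g$ be obtained from $g_0$ by finitely many splittings. Let $\Xi$ be supported in the nodes and be a version of the closing map in each. Then the rotation cone of $\Xi\circ g$ lies in $\K$, and it contains $\xi^2$ for every block with endpoints $(\xi,\eta)$.
\end{proposition}

\begin{proof}
In each block the closing map sends the centre of the first incoming core to the centre of the first outgoing core. This gives a periodic orbit of class $\xi^2$.

Orbits of $\Xi\circ g$ are chains. Fix a block and form the word of an orbit segment as in the preceding proof. Every live visit has type $aa$, so there is at most one $b$ between consecutive letters $e$. Together with (B3), this bounds from above the middle coordinate of the class in the basis of the block. So the rotation cone lies on the side of the plane spanned by $\xi^2,\eta^2$ opposite to $\xi\eta$.

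By Lemma~\ref{lem:initial} the cone also satisfies $\alpha+\beta\ge0$ and $\beta+\gamma\ge0$. These inequalities define the cone over the convex polygon whose vertices are $a-b+c$ and the squares of the endpoints of the blocks. All these vertices lie in $\K$.
\end{proof}

\section{Amplification of small perturbations}\label{sec:amp}

For a map $B$ of the plane write $B_\lambda(p)=\lambda B(p/\lambda)$. The profiles of a rescaled brick $B_\lambda$ have $C^r$ norm of order $\lambda^{1-r}$. We now produce it by a perturbation of order $\lambda^2$, at the price of three additional bricks next to it.

Let $B=[H_\sigma,V_\tau]^{\pm1}$ fit in $[-1,1]^2$. Put $\hat\sigma(t)=\sigma(t)-\sigma(t-3)$, define $\hat\tau$ likewise, and set $\widehat B=[H_{\hat\sigma},V_{\hat\tau}]^{\pm1}$. By Lemma~\ref{lem:bricks}(2), the map $\widehat B$ is supported in the four squares $[-1,1]^2+\{0,3\}^2$. It preserves each of them and equals $B$ on $[-1,1]^2$.

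\begin{proposition}\label{prop:amp}
There are constants $N_0,T\ge1$ with the following property. For $0<\lambda\le\frac1{100}$ and every $B$ as above, $\widehat B_\lambda$ is a product of $N_0$ bricks fitting in $[-T,T]^2$, such that:
\begin{enumerate}
\item two of the vertical profiles equal $\lambda^2\sigma$, and two equal $-\lambda^2\tau$;
\item all other profiles, and all exponents, depend only on $\lambda$ and on the exponent of $B$. These profiles have $C^r$ norm at most $C_r\lambda^{-r}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By inverting the word, it suffices to treat the exponent $+1$. Fix a smooth nondecreasing function $S$ with $S(t)=t$ for $|t|\le20$ and $|S|\le21$. Let $\Phi$ be the product of two shears given by
\[
\Phi(x,z)=\bigl(x+S(Z/\lambda),\,Z\bigr),\qquad Z=z-\lambda x.
\]
Where $|Z|\le20\lambda$ it is linear:
\begin{equation}\label{eq:linear}
\Phi(x,z)=(z/\lambda,\ z-\lambda x),\qquad\Phi^{-1}(X,Z)=(X-Z/\lambda,\ \lambda X).
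\end{equation}
Fix $0\le\chi\le3$, supported in $[-2,2]$ and equal to $3$ on $[-1,1]$. The brick $[H_\chi,V_{\lambda^2\sigma}]$ fits in $[-4,4]\times[-3,3]$. On $|Z|\le\frac12$ it is the vertical shear with profile $-\lambda^2\hat\sigma$. Define
\[
U_\sigma=\Phi^{-1}\circ[H_\chi,V_{\lambda^2\sigma}]\circ\Phi.
\]

A point of the support of $U_\sigma$ satisfies $|x+S(Z/\lambda)|\le4$ and $|Z|\le3$. If $|Z|\le20\lambda$, this gives $|z|\le4\lambda$. Otherwise $|S(Z/\lambda)|\ge20$, so $|x|\ge16$. Therefore
\begin{equation}\label{eq:support}
\supp U_\sigma\subset\{|x|\le25,\ |z|\le4\lambda\}\cup\{16\le|x|\le25,\ |z|\le4\}.
\end{equation}
On $[-10,10]^2$ we have
\[
U_\sigma(x,z)=(x+\lambda\hat\sigma(z/\lambda),z)=(H_{\hat\sigma})_\lambda(x,z).
\]
For $|z|\le4\lambda$ this follows from \eqref{eq:linear}, and for $|z|>4\lambda$ both maps fix the point.

Let $J(x,z)=(z,-x)$, which is a product of three linear shears, and put $U'_\tau=JU_{-\tau}J^{-1}$. On $[-10,10]^2$ this map equals $(V_{\hat\tau})_\lambda$. By \eqref{eq:support}, the supports of $U_\sigma$ and $U'_\tau$ meet only inside $[-4\lambda,4\lambda]^2$. We claim that
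\[
[U_\sigma,U'_\tau]=\widehat B_\lambda.
\]
On $[-5,5]^2$ this follows from the two formulas, since each of the four factors moves a point by at most $\lambda$. A point outside $[-5,5]^2$ lies in at most one of the two supports. Its preimage under the corresponding map lies in the same support and outside $[-1,1]^2$. The other map fixes both points, so the commutator fixes the original point. This proves the claim.

The conjugate of a compactly supported map depends only on the restriction of the conjugating map to the support. All supports and intermediate images above lie in a fixed bounded set. By Lemma~\ref{lem:bricks}(3), we may therefore replace each shear of $\Phi^{-1}$ and of $J$ by a brick fitting in a fixed square, and use the inverse bricks for $\Phi$ and $J^{-1}$. The only unbounded derivatives come from $S(\cdot/\lambda)$. This gives the required word.
\end{proof}

\section{The smooth diffeomorphism}\label{sec:proof}

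\subsection{Generations of blocks}

Put $M=8N_0$ and fix an integer $h\ge2$ with $h^2\ge M$. Let $n_0$ be a large integer, and define
\[
n_k=n_0(k+1)^2,\qquad\omega_k=\frac{\theta^{n_k}}{2T},\qquad\lambda_k=\omega_k^{\,k+1},\qquad\kappa_k=\frac{\omega_k\lambda_k}R.
\]
The initial block is generation $0$. Given a block $N$ of generation $k$, we describe its descendants by their \emph{relative} endpoints, that is, by their coordinates in the basis of endpoints of $N$.

Call a descendant \emph{terminal} if both relative endpoints have $|\cdot|\ge h$. Starting from $N$, split nonterminal blocks with ratio $\theta$ until depth $n_k$ is reached. The nonterminal blocks at depth $n_k$ are \emph{discarded}. Finally split each terminal block once more, with the ratio that gives its two children scale $\kappa_k$ in the chart of $N$. This ratio is at most $\theta$. These children form generation $k+1$.

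At each depth there are at most $2h^2$ nonterminal blocks. So the number of splittings and of discarded blocks is $O(n_k)$.

\begin{lemma}\label{lem:measure}
Let $E\subset[0,1]$ be the set of points lying in an interval of every generation. Its measure tends to $1$ as $n_0\to\infty$.
\end{lemma}

\begin{proof}
The relative endpoints of a terminal block are $\eta$ and $\xi+\eta$ in some order, with $|\xi|<h\le|\eta|$. The primitive vector $\eta$ has positive coordinates, so $\xi\le h\eta$ coordinatewise. Hence the sizes $|\cdot|$ of its actual endpoints have ratio at most $h+1$. For the blocks of any generation the ratio is thus at most $h+2$.

A discarded descendant of such a block $N$ has a relative endpoint of size greater than $n_k$. Its interval is therefore at most $(h+2)/n_k$ times as long as that of $N$. The total length discarded is at most $2h^2(h+2)\sum_k1/n_k$, which is $O(1/n_0)$.
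\end{proof}

Consider the network just before the terminal blocks are split. Each node $N'$ of generation $k+1$ in $N$ is centred in an outgoing core of a terminal block. That core has relative class $\xi^2$ with $|\xi|\ge h$, and the sum of the three coordinates of $\xi^2$ is $|\xi|^2$. By repeated use of Proposition~\ref{prop:split}, the core has at least $M$ images in $N$ before it completes its return. They are translates of it, centred at height $0$ in the outgoing cores of $N$.

Call the first $M$ corresponding images of $N'$ its \emph{stations}, the first being $N'$ itself. By (B1), all images of all these cores before their returns are pairwise disjoint, and they avoid the nodes at positive times. This has two consequences.
\begin{itemize}
\item The orbit segment through the stations is unaffected by splitting terminal blocks and by closing discarded ones.
\item The squares of side $\theta^{n_k}=2T\omega_k$ concentric with the stations are pairwise disjoint, and their centres lie on the line $z=0$.
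\end{itemize}

\subsection{Programs}

A \emph{program} of length $P$ is a list $\pp=(\sigma_i,\tau_i)_{1\le i\le P}$ such that the bricks $B_i=[H_{\sigma_i},V_{\tau_i}]^{(-1)^i}$ fit in $D$. Put $W(\pp)=B_P\circ\dots\circ B_1$, and let $\|\pp\|_r$ be the largest $C^r$ norm of its profiles. Any product of at most $P/2$ bricks fitting in $D$ is given by a program of length $P$, after inserting zero profiles.

Let $P_k=2^kP_0$, where $P_0$ is a multiple of $M$. We choose $P_0$ so large that, for every $k$, the splitting maps inside a block of generation $k$ and the closing maps of its discarded descendants use at most $P_k/4$ bricks. Let $\psi_k$ be their composition, with the closing maps last. In charts it is the same for all blocks of generation $k$.

Let $\pp$ be a program of length $P_{k+1}$. Divide it into $M$ consecutive portions, each of even length $Q=P_k/(4N_0)$. Regard its bricks as fitting in $[-R,R]^2$, and form the maps $\widehat B_i$ of Section~\ref{sec:amp} at that scale. They are supported in $[-4R,4R]^2$. The three additional squares avoid $D\cup O$, so the product of all the $\widehat B_i$ is a version of $W(\pp)$.

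Define $\Theta_k(\pp)$ to be supported in the stations. On the $j$th station of each node, it is the product of the $\widehat B_i$ of the $j$th portion, scaled by $\kappa_k$.

\begin{lemma}\label{lem:program}
There are a program $\mathbf s_k$ of length $P_k$ and a linear map $\Lambda_k$ on lists of profiles with the following properties. For every program $\pp$ of length $P_{k+1}$, the list $\mathbf s_k+\Lambda_k\pp$ is a program and
\[
W(\mathbf s_k+\Lambda_k\pp)=\Theta_k(\pp)\circ\psi_k.
\]
Moreover, with $C_r$ independent of $k$,
\begin{equation}\label{eq:norms}
\|\mathbf s_k\|_r\le C_r\kappa_k^{-r},\qquad\|\Lambda_k\pp\|_r\le\lambda_k^2(R/\omega_k)^r\|\pp\|_r.
\end{equation}
The second bound holds for all lists of profiles supported in $[-R,R]$.
\end{lemma}

\begin{proof}
Fix a position $i\le Q$. At each station, apply Proposition~\ref{prop:amp} with $\lambda=\lambda_k$ to the $i$th brick of its portion, first rescaled by $1/R$. Then rescale the resulting word by $\omega_k$ and centre it at the station. Since $\omega_k\lambda_k/R=\kappa_k$, the word gives the required map. Its $N_0$ bricks fit in the square of side $2T\omega_k$ around the station.

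These squares are disjoint and centred on one horizontal line. The words at different stations have the same exponents and the same horizontal profiles. By Lemma~\ref{lem:bricks}(2), adding their vertical profiles gives a single word of $N_0$ bricks that performs all of them at once. These bricks fit in $D$, since the squares lie in the cores. Thus $\Theta_k(\pp)$ is a product of $N_0Q=P_k/4$ bricks. Together with $\psi_k$ it is given by a program of length $P_k$.

The profiles that do not depend on $\pp$ form $\mathbf s_k$. They are bounded and vary at scale at least $\kappa_k$, which gives the first estimate. Each remaining profile is a sum, over the centres $x_0$ of the stations, of functions
\[
\pm\frac{\omega_k\lambda_k^2}{R}\,\varphi\Bigl(\frac{R(x-x_0)}{\omega_k}\Bigr),
\]
where $\varphi$ is a profile of $\pp$ determined by the station. This defines $\Lambda_k$. The summands have disjoint supports, which gives the second estimate.
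\end{proof}

Let $\mathbf c_k$ be a program of length $P_k$ for the closing map, padded with zeros. For each $q\ge0$ define, by descending induction on $k$,
\[
\pp^q_q=\mathbf c_q,\qquad\pp^q_k=\mathbf s_k+\Lambda_k\pp^q_{k+1}.
\]
Put $f_q=W(\pp^q_0)\circ g_0$, with its natural lift $F_q$.

\begin{lemma}\label{lem:finite}
The cone $\Cone(F_q)$ lies in $\K$. It contains $\xi^2$ for every block of generation $q$ with endpoints $(\xi,\eta)$.
\end{lemma}

\begin{proof}
We show by induction on $k\le q$ that $f_q$ is conjugate to a map $\Xi_k\circ g_k$ of the following form. The network $g_k$ is obtained from $g_0$ by splittings, and its blocks are those of generation $k$ and those discarded earlier. The map $\Xi_k$ is supported in the nodes. It is the closing map in each discarded block, and a version of $W(\pp^q_k)$ in each block of generation $k$.

This holds for $k=0$. Assume it for some $k<q$. In a version, the additional factor $\nu$ commutes with maps supported in $D$, so we may attach it to the first splitting of the block. By Lemma~\ref{lem:program} and Proposition~\ref{prop:split},
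\[
\Xi_k\circ g_k=\Theta\circ g.
\]
Here $g$ is the next network $g_{k+1}$ followed by the closing maps of all discarded blocks, and $\Theta$ equals $\Theta_k(\pp^q_{k+1})$ in each node of generation $k$.

The map $\Theta$ is a product of commuting factors, one for each station. For any factorization $\Theta=\Theta'\Theta''$, the map $\Theta'\Theta''g$ is conjugate to $(g^{-1}\Theta''g)\Theta'g$, by a conjugacy isotopic to the identity. Repeating this operation moves the factor at each station backwards along the orbit to the first station. The images involved are pairwise disjoint, and the maps between stations are translations. So the $M$ portions are composed in their original order in each node of generation $k+1$. Their product is a version of $W(\pp^q_{k+1})$, which completes the induction.

For $k=q$ every block is closed, and Proposition~\ref{prop:close} applies.
\end{proof}

\begin{lemma}\label{lem:converge}
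The maps $f_q$ converge in the $C^\infty$ topology to an area-preserving diffeomorphism.
\end{lemma}

\begin{proof}
By linearity,
\[
\pp^{q+1}_0-\pp^q_0=\Lambda_0\cdots\Lambda_{q-1}\bigl(\mathbf s_q+\Lambda_q\mathbf c_{q+1}-\mathbf c_q\bigr).
\]
Thus \eqref{eq:norms} gives
\[
\|\pp^{q+1}_0-\pp^q_0\|_r\le C_r\,\kappa_q^{-r}\prod_{k<q}\lambda_k^2(R/\omega_k)^r.
\]
The quantity $\log(1/\omega_k)$ is comparable to $(k+1)^2$, while $\log(1/\lambda_k)$ and $\log(1/\kappa_k)$ are comparable to $(k+1)^3$. For $q\ge1$ the right-hand side is therefore at most $\exp(-\varsigma q^4+C_rq^3)$, with $\varsigma>0$ independent of $r$. This is summable for every $r$.

Hence the finitely many profiles of $\pp^q_0$ converge in $C^\infty$. The limit of $W(\pp^q_0)$ is a product of $P_0$ smooth bricks supported in $D$. Its composition with $g_0$ is an area-preserving $C^\infty$ diffeomorphism.
\end{proof}

\subsection{Proof of the main theorem}

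\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $L\in\mathrm{GL}_2(\Q)$ mapping the positive quadrant onto a sector of angle greater than $\pi-\varepsilon/4$. There is a unique linear map $A\in\mathrm{GL}_3(\Q)$ such that
\[
A(\xi^2)=(\eta_1^2-\eta_2^2,\ 2\eta_1\eta_2,\ \eta_1^2+\eta_2^2)\qquad\text{whenever }\eta=L\xi.
\]
It maps $\K$ onto the cone over $\mathbb D\times\{1\}$. For $s\in[0,1]$ put $\xi_s=(1-s,s)$. The ray of $A(\xi_s^2)$ passes through a point of the unit circle whose argument is twice that of $L\xi_s$. This gives a smooth parametrization of an arc of length greater than $2\pi-\varepsilon/2$. By Lemma~\ref{lem:measure}, we can choose $n_0$ so that $E$ has positive measure and its image has length greater than $2\pi-\varepsilon$.

Let $F_\infty$ be the limit of the lifts $F_q$, given by Lemma~\ref{lem:converge}. The lengths of the intervals of generation $q$ tend to zero, so every $s\in E$ is a limit of their left endpoints. By Lemma~\ref{lem:finite} and Theorem~\ref{thm:MZ}, the cone $\Cone(F_\infty)$ contains $\xi_s^2$ for all $s\in E$. In particular $\rho(F_\infty)$ has nonempty interior. The continuity assertion of Theorem~\ref{thm:MZ} now gives $\Cone(F_\infty)\subset\K$.

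Lemma~\ref{lem:section} provides an area-preserving $C^\infty$ diffeomorphism, isotopic to the identity, with a lift $F$ such that $\Cone(F)=A\Cone(F_\infty)$. Its rotation set lies in $\mathbb D$ and contains the image of $E$.
\end{proof}

\end{document}
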